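\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1.25in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\cA}{\mathcal A}
\newcommand{\tX}{\widetilde X}
\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\Sym}{\mathsf{Sym}}
\newcommand{\hP}{\mathsf P}
\newcommand{\hQ}{\mathsf Q}
\newcommand{\hR}{\mathsf R}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\title{Realising Dehn functions by subgroups of hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Brady raised the problem of understanding the Dehn functions of finitely presented subgroups of hyperbolic groups. We prove that every function $f$ occurs, provided that $f(n)/n^2$ is non-decreasing and $\log f$ can be computed in linear time. Examples include $n^\alpha$ for all algebraic $\alpha\ge 2$, $n^2\log n$, functions between polynomial and exponential growth, and functions exceeding any given recursive function. The proof runs a Turing machine inside a self-similar ${\rm CAT}(0)$ square complex.
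\end{abstract}

\maketitle

\section{Introduction}

The Dehn function of a finitely presented group is linear if the group is hyperbolic, and at least quadratic otherwise \cite{Gro}. Brady \cite{Bra} discovered that subgroups of hyperbolic groups can lie above this gap. We show that every sufficiently regular function above the gap is attained by such a subgroup.

Call $f\colon(0,\infty)\to(0,\infty)$ \emph{admissible} if it satisfies two conditions:
\begin{itemize}
\item $f(n)/n^2$ is non-decreasing;
\item a multitape Turing machine computes from $m\in\mathbb N$, in time $O(\lambda(m))$, an integer $\lambda(m)$ such that $\lambda(m)-\log_2f(2^m)$ is bounded.
\end{itemize}

\begin{theorem}\label{thm:main}
For every admissible function $f$ there is a hyperbolic group $G$ with a finitely presented subgroup $H$ whose Dehn function satisfies $\delta_H\asymp f$.
\end{theorem}

\begin{corollary}\label{cor:main}
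The Dehn functions of finitely presented subgroups of hyperbolic groups include:
\begin{enumerate}
\item $n^\alpha$ for every real $\alpha\ge2$ whose first $m$ binary digits can be computed in time $O(2^m)$, such as $e$, $\pi$ and all algebraic $\alpha\ge 2$;
\item $n^2\log\log n$, $n^2\log n$, $n^{\log n}$, $2^{\sqrt n}$ and $2^n$;
\item functions exceeding any given recursive function.
\end{enumerate}
\end{corollary}

\subsection{Dehn functions of groups and of their subgroups}

For arbitrary finitely presented groups the picture is well understood. Brady and Bridson \cite{BB} showed that the exponents $\alpha$ for which $n^\alpha$ is a Dehn function are dense in $[2,\infty)$. General realisation theorems were proved by Sapir, Birget and Rips \cite{SBR} above $n^4$, and by Olshanskii \cite{Ols} down to $n^2$. For subgroups of ${\rm CAT}(0)$ groups, Brady and Forester \cite{BF} found a dense set of exponents, and Brady and Tran \cite{BT} found superexponential examples.

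Much less was known for subgroups of hyperbolic groups. Gersten and Short \cite{GS} proved that finitely presented kernels of homomorphisms to $\Z$ have polynomially bounded Dehn functions, and Llosa Isenrich \cite{Llo} extended this to all abelian quotients. Kropholler, Llosa Isenrich and Soroko \cite{KLS} made the bound explicit for Brady's group, obtaining $n^{96}$; their paper was our starting point. Martelli \cite{Mar} constructed a non-hyperbolic ${\rm CAT}(0)$ subgroup of a hyperbolic group, which has quadratic Dehn function. He asked whether faster growth is possible. Brady and Tran \cite[Question 6.5]{BT} asked for examples above any given polynomial, and for exponential or superexponential ones. Corollary~\ref{cor:main} answers these questions. The analogous realisation problem for distortion functions was recently treated by Dani and Riley \cite{DR1,DR2}.

Some hypothesis on $f$ is needed, since there are only countably many finitely presented groups. We do not claim that ours is optimal: for general groups, Olshanskii allows time $O(2^{2^m})$ for the digits of $\alpha$. Our groups have torsion, $G$ depends on $f$, and we obtain no new information about Brady's own example.

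\subsection{Idea of proof of Theorem~\ref{thm:main}}

We build a group $\Gamma$ acting geometrically on a ${\rm CAT}(0)$ square complex $\tX$. This complex contains copies of large parts of itself, magnified by a factor $L$, which we call \emph{sheets}. Distinct sheets have bounded overlap, and essentially every large Euclidean square lies in a sheet. If we adjoin stable letters that undo the magnification, then all flat regions acquire shortcuts. This is the source of hyperbolicity.

There are finitely many ways to magnify, indexed by an alphabet $\cA$. A loop therefore has one copy of length about $L^k$ for each word in $\cA^k$. We kill all copies of a few loops and obtain a quotient $H$ of $\Gamma$. Flat cylinders in $\tX/\Gamma$ express these relators in terms of one another, following the computation of a machine, so that $H$ is finitely presented. To fill certain relators of length $L^r$ one must pass through a cylinder of area about $f(L^r)$.

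Several ideas come from elsewhere. Magnified squares that carry their identity along wires, to be checked where the wires meet, come from hierarchical tilings \cite{Rob,Moz,DRS}. Kari and Papasoglu \cite{KP} related aperiodic tilings to square complexes, and Martelli's example also has aperiodic flats that are rescaled by a stable letter. The role of our cylinders is modelled on the discs of \cite{SBR}. Storing counters as exponents in recursively defined maps follows Bartholdi and Mitrofanov \cite{BM}. The treatment of sheets is inspired by isolated flats \cite{HK}, cubical small cancellation \cite{Wis} and flaring \cite{BeF}.

\subsection{Structure}

Section~\ref{sec:background} collects the tools we need, including a version of small cancellation theory. Section~\ref{sec:machine} encodes $f$ by operations on words. In Section~\ref{sec:complex} we construct the square complex, and in Section~\ref{sec:groups} the groups $H$ and $G$. Section~\ref{sec:proof} proves that $G$ is hyperbolic and computes $\delta_H$.

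\section{Background}\label{sec:background}

\subsection{Dehn functions}

Write $f\preccurlyeq f'$ if $f(n)\le cf'(cn+c)+cn+c$ for some $c$ and all $n$, and write $f\asymp f'$ if both inequalities hold. The Dehn function of a simply connected combinatorial complex assigns to $n$ the largest area of a loop of length at most $n$. If a group acts properly and cocompactly on such a complex, then it is finitely presented and its Dehn function is equivalent to that of the complex \cite{Alo}. The area of a loop is at least the least $\ell^1$-norm of a $2$-chain that it bounds.

\subsection{Square complexes}

In all our square complexes the edges are directed and are either horizontal or vertical. Opposite sides of a square have the same type and direction, and adjacent sides have different types. Squares are also called \emph{faces}. Distances are combinatorial, and a \emph{straight segment} is a geodesic whose edges have one type. A \emph{grid} is a locally injective map from a Euclidean square tiled by unit squares, and a \emph{strip} is the same for a rectangle of width one.

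Let $W$ be a ${\rm CAT}(0)$ square complex. Collapsing its horizontal edges gives a map to a tree. The preimages of points are trees, called \emph{leaves}. The unions of faces over the edges are called \emph{rows}. We use the following standard facts \cite{Wis}. There is a nearest point projection onto every convex subcomplex $C$. The projection of another convex subcomplex $C'$ is a convex subcomplex $P\subset C$, crossed by exactly the hyperplanes that cross both. If $C\cap C'\ne\emptyset$ then $P=C\cap C'$. Otherwise $C$ and $C'$ are joined by a product $P\times[0,d]$ that meets $C$ only in $P\times 0$.

Let $W_L$ be obtained by cutting every face into $L^2$ faces. Given $i,j\le L$, collapse all but the $i$-th column and the $j$-th row of each subdivided face. This defines a map $W_L\to W$ fixing the original vertices. Averaging over $i$ and $j$ shows that one of these maps takes a given path of length $n$ to a path of length at most $n/L$. The homotopy crosses $O(n)$ faces of $W_L$. We call this \emph{rounding}.

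\subsection{Small cancellation}\label{sec:sc}

We need relators of unbounded size, precise constants, and groups that are not known in advance to act freely. The arguments are adapted from \cite{LS,Wis}.

Let $K$ act on a ${\rm CAT}(0)$ square complex $W$, possibly a tree, preserving types and directions. A \emph{system of cones} is a family of convex subcomplexes $C$, indexed by a $K$-set, together with subgroups $K_C\le\Stab_K(C)$ and numbers $r_C\ge1$. These data are equivariant, and the $K_C$ generate $K$. Equality and stabilisers of cones refer to the indices. We require:
\begin{enumerate}[(C1)]
\item the projection to $C$ of any other cone has diameter less than $r_C$;
\item non-trivial elements of $K_C$ move every vertex of $C$ by at least $100r_C$.
\end{enumerate}

A \emph{diagram} consists of a disc with holes, a holonomy homomorphism from its fundamental group to $K$, and an equivariant map from its universal cover to $W$. The map is transverse to the hyperplanes and takes boundary curves to edge paths. Each hole is assigned a cone $C$ containing its boundary path, and its holonomy lies in $K_C$. Some arcs of the outer boundary may be \emph{marked} and assigned cones that contain them. Holes and marked arcs are called \emph{terminals}.

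The preimages of hyperplanes are \emph{tracks}. They form two families of disjoint curves, whose crossing points are the \emph{squares} of the diagram. Two tracks are \emph{parallel} if, together with two subarcs of terminals, they bound a disc without holes. Every path from a vertex $x$ to $gx$, with $g\in K$, bounds a diagram. If $K$ acts freely, diagrams are dual to van Kampen diagrams over $W/K$.

There are two moves, and neither creates squares.
\begin{enumerate}[(M1)]
\item Suppose that a disc without holes is bounded by a subarc of a terminal and the outer side of a track. Alternatively, suppose that it is bounded by two such subarcs and the outer sides of two parallel tracks, which map to the same side of the carrier of one hyperplane. That side of the carrier is a tree. Compose the map on the disc with the projection to this tree. The terminals stay in their cones and become shorter.
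\item If (M1) is impossible, then parallel tracks are dual to distinct hyperplanes. Suppose that at least $r_C$ parallel tracks leave a terminal with cone $C$. By (C1) they arrive at a terminal with the same cone. A side of one of these tracks maps into a tree, so we may straighten it to a geodesic, which lies in $C$. Cut along it. Either two terminals merge, or we cut off a subdiagram whose outer boundary lies in $C$.
\end{enumerate}
A diagram is \emph{reduced} if neither move applies. In that case the parallel classes of tracks between terminals form two planar graphs without monogons or bigons. By Euler's formula, each graph has at most three edges per vertex.

\begin{lemma}\label{lem:stab}
We have $\Stab_K(C)=K_C$ for every cone $C$. The natural map $\bigoplus K_C^{\rm ab}\to K^{\rm ab}$, with one summand for each orbit of cones, is an isomorphism.
\end{lemma}

\begin{proof}
If the first claim fails, there is a diagram whose whole outer boundary is a terminal with some cone $C$, and whose holonomy lies in $\Stab_K(C)\smallsetminus K_C$. Choose such a counterexample with the fewest holes, say $m\ge1$, and then with the shortest terminals. Every hole has non-trivial holonomy, since otherwise it could be filled.

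The diagram is reduced. Indeed, merging terminals lowers $m$. A subdiagram cut off by (M2) has fewer than $m$ holes, so its holonomy lies in the group of its cone, and it can be discarded. By (C2), every hole therefore meets at least $100$ ends of parallel classes. This gives $100m\le12(m+1)$, which is absurd.

The map in the second claim is onto. For a diagram, let $\chi\in\bigoplus K_C^{\rm ab}$ be the sum of the classes of the holonomies of its holes. If the outer boundary lies in a cone, then $\chi$ is the class of the outer holonomy. This follows from the same argument, since each step above turns a counterexample into a smaller one. In particular $\chi=0$ when the outer boundary is constant, which is injectivity.
\end{proof}

From now on we assume that the cones of the marked arcs lie in distinct $K$-orbits. By Lemma~\ref{lem:stab}, each use of (M2) then lowers the number of holes. Both moves preserve the endpoints of marked arcs in $C/K_C$.

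\begin{lemma}\label{lem:count}
Suppose that all $r_C$ equal $r$. If a reduced diagram has holes of lengths $n_1,\dots,n_m$, marked arcs of lengths $a_1,\dots,a_k$, and $b$ unmarked boundary edges, then
\[
\sum_i a_i+\sum_j n_j\le b+12r(m+k).
\]
\end{lemma}

\begin{proof}
At most $b$ tracks join a terminal to an unmarked edge. Contract each terminal to a point, and puncture the outer region. The classes in each family then form a planar graph with at most $3(m+k)$ edges. Each class has fewer than $r$ tracks, and each track has two ends.
\end{proof}

\begin{lemma}\label{lem:tree}
Suppose that $W$ is a tree.
\begin{enumerate}
\item For each $g\in K\smallsetminus1$ and each vertex $x$, the geodesic $[x,gx]$ contains a segment $[a,b]$ of some cone $C$ such that $d(g'a,b)\le3r_C$ for some $g'\in K_C\smallsetminus1$. In particular, $K$ acts freely.
\item We have $H_1(W/K)=\bigoplus H_1(C/K_C)$. A cycle $z$ with components $z_C$ satisfies $\|z\|_1\ge\frac12\sum\|z_C\|_1$.
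\end{enumerate}
\end{lemma}

\begin{proof}
Take a reduced diagram for $[x,gx]$ in which all holes have non-trivial holonomy. It is dual to a planar map whose interior regions have at least $100$ sides. Greendlinger's lemma for such maps \cite[V.4.3]{LS} gives a region bounded by a subpath of $[x,gx]$ and at most three interior arcs. This proves (1). The direct sum in (2) now follows from Lemma~\ref{lem:stab}. Removing the region just found shortens the boundary by at least half the perimeter of that region, so induction gives the inequality.
\end{proof}

\section{Operations on words}\label{sec:machine}

Fix an admissible function $f$. An \emph{operation} on words over a finite alphabet $\cA$ is a partial map $s$ defined recursively by
\[
s(\emptyset)=\emptyset,\qquad s(\xi w)=s(\xi)\,s|_\xi(w)\qquad(\xi\in\cA).
\]
Here $\xi\mapsto s(\xi)$ is a partial injection of $\cA$, and the \emph{restriction} $s|_\xi$ is a word in operations, applied from left to right. We use two kinds. A \emph{total} operation permutes $\cA$ and restricts to words in total operations. A \emph{filter} fixes the letters on which it is defined and restricts to single filters.

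\begin{proposition}\label{prop:machine}
There are an integer $L\ge1000$ with $L\equiv1\pmod 8$ and a finite set of total operations and filters, whose restrictions are words in this set of length at most $L-8$, with the following properties. The set contains total operations $\nu^{\pm1}$ and filters $F_1,F_2,F_3$; put
\[
\theta_1=F_1,\qquad\theta_2=\nu F_2\nu^{-1},\qquad\theta_3=\nu F_3\nu^{-1}.
\]
For $r\ge1$ there are an integer $t(r)>r$ and words $w_{r,j}$ of length $j+1$, for $r\le j\le t(r)$. Each $w_{r,j+1}$ is obtained from $w_{r,j}$ by adding a letter in front, and the following hold.
\begin{enumerate}
\item There is $c>0$ with $c^{-1}f(L^r/4)\le L^{2t(r)}\le cf(4L^r)$ for all $r$.
\item The maps $\theta_1$ and $\theta_2$ are both undefined on $w$ if and only if $w$ has a prefix $w_{r,j}$ with $j<t(r)$. Also, $\theta_1$ is undefined on $w_{r,t(r)}$.
\item The map $\theta_3$ is defined on every word with a prefix $w_{r,j}$ with $j>r$. It is undefined on $w_{r,r}$, and on $\xi w_{r,j}$ unless this word is $w_{r,j+1}$.
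\end{enumerate}
\end{proposition}

Note that each $\theta_i$ is the identity on its domain.

\begin{proof}
\emph{Step 1 (A clock).} Given $L$ and $r$, compute an integer $m$ within $2$ of $r\log_2L$. Let $t(r)$ be the maximum of $r+1$ and an integer within $2$ of $\lambda(m)/(2\log_2L)$. Then (1) holds. The function $t$ is computable in time $O(t(r))$, with a number of tapes that does not depend on $L$.

Consider the following machine. It guesses $r$ in binary and is deterministic afterwards. In parallel it writes out $r$ and $t(r)$ in unary. Two further tapes each receive one token per step. As soon as a unary string is ready, the machine cancels its letters against the corresponding tokens. By linear speed-up \cite{HS}, we may perform any fixed number of elementary moves in one step. If that number is large enough, the two strings are exhausted exactly at steps $r$ and $t(r)$. The finite control records both events, and the machine stops at the second.

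We implement the tapes by $p$ stacks, each receiving at most one push or pop per step. The speed-up enlarges the stack alphabet and the control, so $p$ does not depend on $L$. We may therefore fix $L\ge3p+9$. The first step pushes bottom markers, which are never popped. A transition specifies the old and new states and the letters pushed or popped. A sequence of transitions is a computation exactly when its states fit together, starting from the initial state, and each pop names the letter of the matching push.

\emph{Step 2 (Matching pops with pushes).} Regard the stack letters as non-zero elements of a finite abelian group. A letter of $\cA$ consists of a transition or an end mark $\bot$, a \emph{flag} in $\Z/2$, and one \emph{register} in this group for each stack. It is \emph{clean} if its flag and registers are zero. Let $w_{r,j}$ be the clean word listing the first $j$ transitions of the computation that guesses $r$, latest first, followed by $\bot$.

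For each stack $i$, let $c_i$ be the total operation that flips the flag and has the following restrictions. If $\xi$ pops stack $i$, then $c_i|_\xi=c_ic_i$. If $\xi$ pushes onto stack $i$ and has flag $0$, then $c_i|_\xi$ is empty. In all other cases $c_i|_\xi=c_i$. Thus the exponent in $c_i^{2^d}$ is doubled by a pop and, if $d\ge1$, halved by a push.

For each stack letter $a$, define a total operation $m_{i,a}$ as follows. If $\xi$ pushes onto stack $i$ and has flag $1$, then $m_{i,a}$ adds $a$ to register $i$ and has empty restriction. Otherwise it fixes $\xi$ and restricts to itself.

Apply $c_im_{i,a}c_i^{-1}$ to a word with zero flags. Its successive restrictions are $c_i^{2^d}m_{i,a}c_i^{-2^d}$, where $d$ is the number of pops minus the number of pushes read so far. The flag seen by $m_{i,a}$ is $1$ exactly when $d=0$. Hence the only effect is to add $a$ to the register of the first unmatched push.

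Let $\nu$ fix every letter $\xi$, and put
\[
\nu|_\xi=\Bigl(\prod c_im_{i,a}c_i^{-1}\Bigr)\nu,
\]
where the product runs over the pops $(i,a)$ of $\xi$. On a clean word, $\nu$ writes the letter named by each pop into the register of the matching push. A finite automaton reading $\nu(w)$ can therefore decide whether a clean word $w$ ending in $\bot$ records a computation. Include the inverses of all these operations. Every restriction has length at most $3p+1$.

\emph{Step 3 (The filters).} Given a regular set of words ending at their first $\bot$, the states of an automaton define a filter that is undefined exactly on the words with a prefix in that set. For $F_1$ take the clean words. For $F_2$ take the words that pass the test of Step~2 and whose latest state records the first event but not the second. For $F_3$ take all words except those that begin with a clean letter, pass the test, and record a transition after the first event. Properties (2) and (3) follow, because $\nu$ fixes first letters and a computation that has made its guess has at most one continuation.
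\end{proof}

\section{A self-similar square complex}\label{sec:complex}

\subsection{The base complex}

Put $h=8000$ and $\ell=(L+1)h$. The \emph{flower} is the directed graph with vertices $i\in\Z/(L+1)$, an arc of length $Lh$ from $i$ to $i+1$, and an arc of length $h$ from $i+1$ to $i$. The long arcs form the \emph{outer cycle}, of length $L\ell$. The short arcs form the \emph{inner cycle}, and the two arcs between $i$ and $i+1$ form a \emph{petal}. The inner cycle and the petals have length $\ell$. Attaching discs along all these cycles gives a sphere.

A \emph{tube} is the product of a horizontal circle and a vertical path whose edges are labelled by operations. Labels that we do not mention are the identity. Let $M$ be the square complex consisting of:
\begin{itemize}
\item three circles $\hP,\hQ,\hR$ of length $\ell$, called \emph{hubs};
\item two tubes of length $8$ from $\hP$ to $\hR$, labelled $\theta_1$ and $\theta_2$, and one from $\hQ$ to $\hP$, labelled $\theta_3$;
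\item for $q\in\{\hQ,\hR\}$, a \emph{stub}, which is a tube of length $1$ from $q$ to a free end;
\item for $q\in\{\hQ,\hR\}$ and $\xi\in\cA$, a flower with the following tubes attached. Tubes of length $8$ join its petals to $\hR$. A tube of length $8$ joins its inner cycle to $\hP$ if $q=\hQ$, and to $\hR$ if $q=\hR$. A \emph{long tube} of length $L\ell-1$ runs to its outer cycle from a free end, called the \emph{rim} $(q,\xi)$.
\end{itemize}
All gluings respect directions. Thus $M$ is a graph of graphs over a labelled directed graph. Every vertex of $M$ has a horizontal position and a height in $\Z/8$, which increase by one along directed edges. Hubs and flowers have height $0$.

We enlarge the underlying graph to a graph $\Lambda$. Add a vertex $z_j$ of height $j$ for each $j\in\Z/8$. For each edge leaving height $j$ with label $s$, and each $\xi$ in the domain of $s$, add a path of length $L$ from $z_j$ to $z_{j+1}$. Its labels spell $s|_\xi$, starting at the fifth edge. For the stub at $q$, add instead a path of length $L$ from $z_0$ to the rim $(q,\xi)$. Apply the same rule to the new edges, using only one path for given endpoints and labels, so that the process stops. Finally, identify the first four edges of all paths leaving $z_j$, and the last four edges of all paths entering $z_j$.

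Extend $M$ to a square complex $N$ over $\Lambda$, using circles of length $8L$ as fibres. There is one exception: after its fourth edge, a path to a rim carries a circle of length $L\ell$, which is attached by wrapping around the shorter circle. Let $N^+$ be the new part, so that $N^+\cap M$ is the union of the rims. Every vertical edge of $N$ has exactly two faces, one on each side.

Let $\widehat\Lambda$ have vertices $(z,\xi)$ for $z$ a vertex of $\Lambda$ and $\xi\in\cA$. For each edge from $z$ to $z'$ with label $s$, it has an edge from $(z,\xi)$ to $(z',s(\xi))$ whenever $s(\xi)$ is defined. Let $\widehat N\to N$ be the pullback of the immersion $\widehat\Lambda\to\Lambda$. There is a surjection $\psi\colon\widehat N_L\to N^+$ that sends each edge of $\widehat\Lambda$ to the corresponding path and multiplies horizontal positions by $L$. It maps the free ends of the subdivided stubs isomorphically to the rims. Glue along these isomorphisms to form
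\[
B=\widehat N_L\cup M,\qquad\psi\colon B\to N.
\]
The subdivided faces of $\widehat N$ are called \emph{blocks}, and the edges and vertices of $\widehat N$ are called \emph{old}.

The \emph{class} of a vertex of $N$ or $B$ is its position and height $(i,j)\in(\Z/8)^2$. Since $L\equiv1\pmod8$, an old vertex has the same class in $\widehat N$ and in $B$. If $i+j$ is even, we call the vertex \emph{even}; its horizontal edges are \emph{active} and its vertical edges are \emph{passive} there. At an \emph{odd} vertex the roles are exchanged. Thus each edge is active at exactly one end. The \emph{parity} of a face at a vertical edge is the parity of its column, and at a horizontal edge it is the parity of its row.

On each vertical side of a block over a stub, the even vertex at height $5$ or $6$ in the block is called a \emph{transition}. An edge of $B$ is \emph{special} if it lies in an old edge, but not in a rim and not above a transition. The images of special edges are the special edges of $N$. Each of these has two faces, of opposite parities. The vertices of $B$ are of three kinds:
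\begin{itemize}
\item \emph{corners}, which are the old vertices outside the rims;
\item \emph{crossings}, which lie inside an old edge between two special edges;
\item \emph{gates}, which are all other vertices, including transitions and the vertices of $M$.
\end{itemize}
A crossing on an old edge $\kappa$ is a \emph{detector} if its special edges are active, its class differs from the classes of the ends of $\kappa$, and $\kappa$ lies over a non-special edge of $N$.

\subsection{Symbols and local groups}

Consider pairs $(\rho,\varepsilon)$, where $\rho$ is a face of $B$ and $\varepsilon$ is a non-special edge of $\rho$. Suppose that $\rho$ and $\rho'$ share an edge at a vertex $v$, and that their other edges $\varepsilon,\varepsilon'$ at $v$ are non-special. Identify $(\rho,\varepsilon)$ with $(\rho',\varepsilon')$ if $\varepsilon$ and $\varepsilon'$ are active at $v$, or if $v$ is a crossing other than a detector. The equivalence classes $\langle\rho,\varepsilon\rangle$ are the \emph{symbols}. They form a finite set $\Sym$. Each symbol is horizontal or vertical and has a parity.

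A symbol is \emph{pure} if it is active at a crossing, \emph{probing} if it is passive at a detector, and \emph{fixed} if it is passive at another crossing. In these cases its \emph{class} is that of the crossing. All other symbols are \emph{plain}; each of them lives on active edges at a single gate. The four kinds are disjoint.

Each face $\sigma$ of $N$ receives a set of symbols on each of its edges, called its \emph{ports}. On a special edge these are all symbols with the parity of $\sigma$. On non-special edges we take the smallest sets satisfying three rules.
\begin{enumerate}[(P1)]
\item The symbol $\langle\rho,\varepsilon\rangle$ is a port of $\psi(\rho)$ on $\psi(\varepsilon)$.
\item Suppose that two faces share an edge at $v$ that is special or is passive at $v$. If their other edges at $v$ are non-special, then they have the same ports on these edges.
\item On the edge above a transition, each face has as ports all fixed symbols with its parity and with the class of the transition.
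\end{enumerate}
Following these rules along a line shows where a symbol can be a port on non-special edges.
\begin{enumerate}[(F1)]
\item A pure or plain symbol occurs only on active edges at the image of its crossing or gate. A probing or fixed symbol occurs only within distance two of the image of its crossing. A fixed symbol also occurs on the two edges above each transition of its class.
\item A horizontal symbol occupies at most four consecutive edges in one row of $B$, and likewise in $N$. In each complex it therefore meets at most one vertex of each class.
\item Distinct faces at an edge have no common port. At the image of a gate, a symbol is a port on at most one non-special passive edge.
\end{enumerate}

Let $A$ be the $\F_3$-vector space with basis $\Sym$, and let $A_\pi$ be the span of the pure symbols of class $\pi$. For an edge $\varepsilon$ of $N$, let $\partial$ send each port on $\varepsilon$ to its face, and extend linearly. The \emph{values} from $\sigma$ to $\sigma'$ are the elements of
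\[
A_\varepsilon(\sigma,\sigma')=\{a\in\operatorname{span}(\text{ports on }\varepsilon):\partial a=\sigma'-\sigma\}.
\]
We use the same notation for cells of $\widehat N$, referring to their images in $N$.

For each class $\pi$, let $\Omega_\pi$ be the $A$-set generated by $\Sym$ and by one point $\omega(v,\alpha)$ for each gate $v$ of class $\pi$ and each active edge $\alpha$ at $v$. We impose three kinds of relations.
\begin{enumerate}[(R1)]
\item If a face $\rho$ at a gate $v$ of class $\pi$ has active edge $\alpha$ and passive edge $\beta$ there, then
\[
\langle\rho,\alpha\rangle\cdot\langle\rho,\beta\rangle=\omega(v,\alpha).
\]
If $\beta$ is the special edge at a transition, then $\langle\rho,\beta\rangle$ means the symbol of the face and edge of $M$ over which the block of $\rho$ and its side lie.
\item Let $v$ be a detector of class $\pi$ on $\kappa$. Let $\rho,\rho'$ be faces at $v$ that share a special edge, lie in blocks $\tau,\tau'$ and have passive edges $\beta,\beta'$. Then $a\cdot\langle\rho',\beta'\rangle=\langle\rho,\beta\rangle$ for all $a\in A_\kappa(\tau,\tau')$. We allow $\rho=\rho'$.
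\item The group $A$ fixes each fixed symbol of class $\pi$, and $A_\pi$ acts trivially on $\Omega_\pi$.
\end{enumerate}
Record each relation (R1) as an edge from $\langle\rho,\beta\rangle$ to $\omega(v,\alpha)$ with label $\langle\rho,\alpha\rangle$. This defines a graph $\Delta_\pi$, in which we include as isolated vertices the symbols that are neither fixed nor probing of class $\pi$ and meet no edge.

\begin{lemma}\label{lem:orbits}
Within each component of $\Delta_\pi$ the labels are distinct. The set $\Sym$ embeds in $\Omega_\pi$, and symbols in one orbit have the same parity. For symbols $e,e'$ and $y\in A$, the equation $y\cdot e=e'$ has the following meaning.
\begin{enumerate}
\item If $e$ is fixed of class $\pi$, then $e'=e$.
\item If $e$ is probing of class $\pi$, then $e$ and $e'$ are related by (R2), with $y\equiv a\pmod{A_\pi}$.
\item Otherwise, $y$ is congruent modulo $A_\pi$ to the signed sum of the labels along a path from $e$ to $e'$ in $\Delta_\pi$.
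\end{enumerate}
\end{lemma}

\begin{proof}
By (F1), fixed and probing symbols of class $\pi$ do not occur in $\Delta_\pi$. So the three descriptions follow from the relations, all of which preserve parity.

If $\pi$ is even, the labels are horizontal symbols. By (F2), each labels two edges of $\Delta_\pi$, and these lie in components of opposite parities. If $\pi$ is odd, the symbols on edges of $\Delta_\pi$ are horizontal, so each lies on a single edge. Each non-trivial component is then a path of length two, with labels of opposite parities. In both cases no label lies in $A_\pi$. Hence the label sum of a path determines its endpoints when they are distinct, and is then non-zero modulo $A_\pi$.

In (R2), no port of $\kappa$ lies in $A_\pi$, by (F1) and the definition of a detector. Distinct faces at $\kappa$ therefore give distinct points.
\end{proof}

Let $V_\pi=\F_3[\Omega_\pi]\rtimes A$, a finite group. At a vertex of class $\pi$, we regard values on passive edges as elements of $\F_3[\Sym]\le\F_3[\Omega_\pi]$, and values on active edges as elements of the complement $A$. A \emph{gallery} around a vertex of $N$ is a sequence of faces at that vertex, with consecutive faces joined by a value on a common edge. It has a product in $V_\pi$.

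Attach to each edge of $N$ the groupoid of its values, and to each vertex the groupoid of products of galleries. In both cases the objects are the adjacent faces. This defines a complex of finite groups $X$ over $N$ with trivial face groups.

The link in the local development at a vertex has an edge $(\sigma,g)$ for each morphism $g$ from a base face to $\sigma$. Two such edges meet when they differ by a value. This graph is bipartite. It has no double edges, since the two factors of $V_\pi$ intersect trivially. By \cite[III.$\mathcal C$.4.17]{BH}, the group $\Gamma=\pi_1X$ acts properly and cocompactly on a ${\rm CAT}(0)$ square complex $\tX$, with trivial face stabilisers.

A $4$-cycle in a link has non-zero passive values $x,x'$ and active values $y,y'$ with $xyx'y'=1$, that is,
\begin{equation}\label{eq:square}
y'=-y,\qquad x=-y\cdot x'.
\end{equation}
Over $M$ every face has one port on each edge, and (R1) shows that all local groups are trivial. So $M$ is a subcomplex of $X$. We write $\tX^+$ for any component of the preimage of $N^+$.

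\subsection{The self-embedding}

Fix a vertex $v$ of $N$ of class $\pi$. A face at $v$ is determined by its passive and active edges, and we write it as $(\beta,\alpha)$. By (P2), a port on an active edge at $v$ belongs to the faces along a single passive edge $\beta$. We let $\partial$ send such a port to $\beta$.

\begin{lemma}\label{lem:transport}
Let $e$ be a port of $(\beta,\alpha)$ on $\beta$. Let $y$ be a combination of ports on active edges at $v$, with $\partial y=\beta-\beta'$. If $y\cdot e$ is a symbol, then the face $(\beta',\alpha)$ exists and $y\cdot e$ is one of its ports on $\beta'$.
\end{lemma}

\begin{proof}
Put $e'=y\cdot e$. If $\beta'$ is special, the claim holds because $e$ and $e'$ have the same parity. If $v$ is the image of a crossing whose special edges are active, then $e$ is fixed or probing of class $\pi$. The claim then follows from Lemma~\ref{lem:orbits} and (P2).

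In the remaining case, $v$ is the image of a gate and $\beta'$ is non-special. No port on an active edge at $v$ lies in $A_\pi$. If $e$ is fixed or probing of class $\pi$, then $v$ is the image of a transition, by (F1). For fixed $e$ the claim is (P3). For probing $e$, the edge $\beta$ is special, so $y\ne0$. The symbols in $y$ occur only on edges at $v$, and hence not on the old edge $\kappa$ in (R2). So $e'$ is not a symbol, and this case does not arise.

Otherwise, $y$ is the label sum of a path from $e$ to $e'$ in $\Delta_\pi$. The labels are distinct, so every edge in the $1$-chain of this path has as label a port on an active edge at $v$. By (F2), applied to the label if $\pi$ is even and to $e$ if $\pi$ is odd, all these edges come from gates over $v$.

If $e'=e$, then $\partial y=0$ and $\beta'=\beta$. If not, then (F3) shows that $e$ and $e'$ come from faces $(\beta_1,\alpha_1)$ and $(\beta_1',\alpha_1)$, with $\partial y=\beta_1-\beta_1'$. If $\beta$ is non-special, then $(\beta_1,\alpha_1)=(\beta,\alpha)$, and so $\beta_1'=\beta'$. If $\beta$ is special, then $\beta\ne\beta'$. The equation $\beta_1-\beta_1'=\beta-\beta'$ over $\F_3$ then forces $\beta_1'=\beta'$, and $\alpha_1=\alpha$ by parity.
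\end{proof}

\begin{lemma}\label{lem:convex}
Suppose that a gallery around $v$ from $\sigma_0$ to $\sigma$ has product $xy$, with $x\in\F_3[\Sym]$ and $y\in A$. Then $x$ and $y$ are the values of a gallery of two steps from $\sigma_0$ to $\sigma$.
\end{lemma}

\begin{proof}
Write $\sigma_0=(\beta_0,\alpha_0)$ and $\sigma=(\beta,\alpha)$. We have $x=\sum y_i\cdot x_i$. Here $x_i$ is the value on the $i$-th passive edge $\beta_i$ crossed, and $y_i$ is the sum of the preceding active values, so that $\partial y_i=\beta_i-\beta_0$.

If $e$ is a port of $(\beta_i,\alpha')$, give the point $y_i\cdot e$ the colour $\alpha'$. Lemma~\ref{lem:transport}, applied to $y_i-y_j$, shows that this is well defined. The colours in $x$, counted with coefficients, add up to $\alpha-\alpha_0$. Every point in the support of $x$ is a symbol, so by the same lemma it is a port on $\beta_0$ of the face with its colour. Thus $x$ is a value from $\sigma_0$ to $(\beta_0,\alpha)$.

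Finally, $\partial y=\beta-\beta_0$. Away from the branch points of flowers, the link of $v$ in $N$ is complete bipartite, so all symbols in $y$ are ports on $\alpha$. At a branch point there is just one port for each passive edge, and the same conclusion holds. So $y$ is a value from $(\beta_0,\alpha)$ to $\sigma$.
\end{proof}

Let $\widehat X$ be the pullback of $X$ to $\widehat N$, with the same local groups. Each component of its development is identified with a convex subcomplex of $\tX$ that is a union of leaves and rows.

Define $\varphi\colon\widehat X_L\to X$ over $\psi$ as follows. Crossing a non-special edge $\varepsilon$ from $\rho$ to $\rho'$ is sent to the value $\langle\rho',\varepsilon\rangle-\langle\rho,\varepsilon\rangle$. Crossing a special edge, inside an old edge, with value $a$ is sent to the same value $a$. At a corner, each element of $V_\pi$ is sent to itself.

\begin{proposition}\label{prop:phi}
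The map $\varphi$ is a morphism of complexes of groups and a local isometry.
\end{proposition}

\begin{proof}
At a gate, the relation to check is \eqref{eq:square} for the four surrounding faces, and it follows from (R1). At a crossing, the relations say that crossing the old edge commutes with crossing the transverse edge. This is (R2) at a detector and (R3) elsewhere. At a corner there is nothing to check, because its class is preserved.

At gates and crossings, a complete bipartite graph is immersed in a simple bipartite graph. Such an immersion is injective and has full image. At a corner, the link is mapped by sending $(\sigma,g)$ to $g$, placed in the quadrant of $\sigma$. Two vertices of the image coincide or are adjacent only if the corresponding elements differ by a product $xy$. By Lemma~\ref{lem:convex}, the same relation then holds in the source. So again the map is injective with full image.
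\end{proof}

Thus each component $\widehat S$ of the development of $\widehat X$, once subdivided, embeds as a convex subcomplex $S$ of some $\tX^+$. The $\Gamma$-translates of these subcomplexes are the \emph{sheets}. They are indexed by the cosets of the images under $\varphi$ of the fundamental groups of the components of $\widehat X$.

\subsection{Isolation of the sheets}

Consider the image $v$ of a gate in $\widehat N_L$ that is neither a transition nor on a rim. Call $v$ \emph{rigid} if distinct gates over $v$ have no symbol in common.

By (F2), only vertical symbols can be shared, and they must be pure or fixed. So $v$ is rigid if it has distance at least three from the special horizontal lines. At distance one or two, $v$ is rigid provided that the crossing at the near end of its column has active special edges and a class different from those of the two adjacent corners. In that case its vertical symbols are probing, or they lie next to an old edge with only one block on each side. Hence any eight consecutive vertices on a line inside a block include a rigid one.

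\begin{lemma}\label{lem:rigid}
Let $v$ be the image of a gate in the interior of a block. Every $4$-cycle in a link over $v$ has faces on both sides of the vertical line through $v$. At any rigid vertex, every $4$-cycle is the image of a gate, and each of its four values determines this gate.
\end{lemma}

\begin{proof}
Let $\Delta$ be the part of $\Delta_\pi$ coming from gates over $v$. By \eqref{eq:square}, $y$ takes each symbol $e$ in the support of $x'$ to a symbol. As in Lemma~\ref{lem:transport}, $y\ne0$ is then the label sum of a path from $e$ in $\Delta$.

If $v$ is odd, this path has length two. Hence $y$ joins faces on opposite sides of the vertical line. If $v$ is even, the components of $\Delta$ are subdivided stars, because a gate has shared symbols on at most one of its vertical edges. Each label occurs once in each parity, so $y$ determines at most one such $e$ of each parity. The coefficients of $x'$ add up to zero, so its support has exactly one symbol of each parity. Again $x'$ joins faces on opposite sides.

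If $v$ is rigid, all components of $\Delta$ have length two, and distinct gates have distinct labels. So $y$ determines a gate, and $x'$ is supported on the symbols of that gate. The condition on $\partial x'$ determines its coefficients.
\end{proof}

\begin{proposition}\label{prop:sheets}
Let $S\subset\tX^+$ be a sheet.
\begin{enumerate}
\item A strip in $\tX^+$ of length at least $40$ with a long side in $S$ lies in $S$.
\item The projection to $S$ of any other sheet has diameter less than $L$.
\item Every grid in $\tX^+$ of side at least $4L$ lies in a sheet.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) By convexity, it suffices to find one face of the strip in $S$. Suppose that the side lies on a rim, or meets the interior of an old edge lying over a special edge of $N$. Then $S$ contains all faces of $\tX^+$ along one of its edges, and we are done. Otherwise the side passes through a rigid vertex, or through two detectors of different classes $\pi,\pi'$ on one old edge $\kappa$.

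At a rigid vertex, two faces of the strip outside $S$ would form a $4$-cycle with two faces of $S$. By Lemma~\ref{lem:rigid}, this cycle is the one in $S$, a contradiction.

In the other case, choose a block $\tau$ of $S$ along $\kappa$. Let $y$ be the value leading from $\tau$ into the strip. By \eqref{eq:square} and (R3), $y$ is constant along $\kappa$. By \eqref{eq:square} and Lemma~\ref{lem:orbits}(2), we have $y=a+b=a'+b'$. Here $a,a'$ are values on $\kappa$ leading from $\tau$ to faces of $\widehat N$, while $b\in A_\pi$ and $b'\in A_{\pi'}$. The ports of $\kappa$, the pure symbols of class $\pi$ and those of class $\pi'$ are pairwise disjoint. Hence $y=a$, and the strip lies in $S$.

(2) Suppose that the projection $P$ of a sheet $S'$ has diameter at least $L$. If $S$ and $S'$ are disjoint, then the product $P\times[0,d]$ forces $P$ to lie in a horizontal or vertical tree. It then contains a strip contradicting (1).

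So $S\cap S'$ contains a geodesic of length $L-1$. This geodesic splits into at most three pieces, each lying in one block. The convex hull of the longest piece contains a straight segment of length $40$. By (1), a strip of the block along this segment lies in $S'$. One side of the strip passes through a rigid vertex, where the value between two faces of the strip determines a gate of $B$. The parametrisations of $S$ and $S'$ therefore agree on a face. Face stabilisers are trivial, so $S=S'$.

(3) Project the grid to $N$. A fold can only occur along a whole line of the grid. By Lemma~\ref{lem:rigid}, there is no fold along a vertical line that runs through the interiors of blocks. So the grid crosses the full width of a block. Each non-special horizontal line meets a rigid vertex there, and hence is not a fold either.

Consequently the grid contains a horizontal segment crossing a block at height three. All its interior vertices are rigid. Consecutive ones share a value, so their gates lie in the same block of $B$. Thus a segment of length $L-2$ lies in a sheet, and repeated use of (1) absorbs the whole grid.
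\end{proof}

\section{The groups $H$ and $G$}\label{sec:groups}

\subsection{The relators}

Put $Z_0=M$. Given $Z_k\to X$, pull it back to $\widehat X$, subdivide, and compose with $\varphi$. Call the result $Z_{k+1}\to X$. Then $Z_k$ is a graph of graphs. It contains one copy of each hub and each flower, magnified by $L^k$, for each word $w\in\cA^k$. The first letter of $w$ is the one introduced at the first step. We denote the copies of the hubs by $(q,w)$.

By the definition of $\Lambda$, a tube labelled $\theta$ that starts at $(q,w)$ arrives at the copy with word $\theta(w)$ if this is defined. Otherwise the tube has a gap. It has only one gap, because $\theta$ contains at most one filter, and filters restrict to single filters. So every fibre of $Z_k$ is joined along a tube to a hub or a flower.

The free end of the stub at $(q,\xi w)$ has the same image in $X$ as the copy of the rim $(q,\xi)$ with word $w$. Glue all these pairs of circles, and call the union $Z$.

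A \emph{cone of level $k$} is an elevation to $\tX$ of a fibre of $Z_k$, at any real height. Glued fibres are given the smaller of their two levels. A cone $C$ is a subtree of a leaf. Let $K_C\le\Gamma$ be the corresponding copy of the fundamental group of the fibre, and put $r_C=L^k$. The cones of level $k+1$ are the images, in the sheets $S$, of the cones of level $k$ in $\widehat S$.

\begin{lemma}\label{lem:overlap}
Let $C$ be a cone.
\begin{enumerate}
\item Any other cone meets $C$ in a set of diameter less than $r_C$.
\item A strip with a side of length at least $r_C$ in $C$ lies in an elevation of a row of $Z$ adjacent to $C$.
\end{enumerate}
\end{lemma}

\begin{proof}
We induct on the level $k$. A cone of level $0$ is a whole leaf over $M$, and it is the only cone in that leaf. All rows adjacent to it come from $Z$.

Let $k\ge1$. Two cones with an overlap of diameter at least $L^k$ lie in the same sheet $S$, by Proposition~\ref{prop:sheets}(2). They come from cones in $\widehat S$ with an overlap of diameter at least $L^{k-1}$, and these coincide by induction. Similarly, a strip as in (2) lies in $S$ by Proposition~\ref{prop:sheets}(1). In $\widehat S$ it lies either inside the row through the cone, or inside an adjacent row, to which the inductive hypothesis applies.
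\end{proof}

The cones in a leaf $T$ thus form a system of cones for the group $K_T$ generated by their groups. Let $K\lhd\Gamma$ be generated by all the $K_T$, and put
\[
H=\Gamma/K,\qquad Y=\tX/K.
\]

\begin{proposition}\label{prop:K}
Non-trivial elements of $K$ move every vertex by more than $1000$. We have $K\cap\Stab(T)=K_T$ for every leaf $T$, and $Y$ is a tree of the graphs $T/K_T$.
\end{proposition}

\begin{proof}
Let $E\subset T$ be a side of a row, and let $K_E\le K_T$ be the group of the middle leaf of that row. We claim that
\begin{equation}\label{eq:lift}
g\in K_T\ \text{ and }\ d(E,gE)\le1000\quad\Longrightarrow\quad g\in K_E.
\end{equation}
Choose $x\in E$ with $d(gx,E)\le1000$, and induct on $d(x,gx)$. If $g\ne1$, take $[a,b]\subset C$ and $g'$ from Lemma~\ref{lem:tree}. All of $[a,b]$ lies in $E$, except for at most its last $1000$ edges. By Lemma~\ref{lem:overlap}(2), this part lies in a line $C'\subset C$ that bounds an elevated row of $Z$ inside the given row.

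If $C$ covers a circle, then $C'=C$. If $C$ covers a flower, then distinct $K_C$-translates of $C'$ are at distance at least $hr_C$, whereas $d(C',g'C')\le3r_C+1000$. In both cases $g'$ preserves $C'$, so $g'\in K_E$. Replacing $g$ by $g'^{-1}g$ lowers $d(x,gx)$, which proves \eqref{eq:lift}.

The group $\Gamma$ splits as a graph of groups whose vertex and edge groups are stabilisers of leaves and rows. By \eqref{eq:lift}, each $K_T$ meets the stabiliser of an adjacent row in $K_E$. Hence $H$ splits as the graph of the quotient groups, which proves the second sentence.

Finally, suppose that $g\in K$ moves a vertex $x$ by at most $1000$. The geodesic $[x,gx]$ projects to a closed path in the tree underlying $Y$. If this path is not constant, it backtracks. Then some element of some $K_T$ takes one row to a different row, with sides at most $1000$ apart. This contradicts \eqref{eq:lift}. So $g$ lies in some $K_T$, and Lemma~\ref{lem:tree} gives $g=1$.
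\end{proof}

A \emph{domain} is a connected union $D\subset\tX$ of leaves and rows with two properties. It is invariant under the stabiliser of each of its leaves. It also contains every row adjacent to one of its leaves, except possibly rows labelled by filters. Both $\tX$ and the complexes $\widehat S$ are domains.

Let $K_D$ be generated by the $K_T$ with $T\subset D$. By Proposition~\ref{prop:K}, the tree underlying $D/K_D$ immerses in the tree underlying $Y$. Hence $D/K_D$ embeds in $Y$, and $K\cap\Stab(D)=K_D$. The same holds for the components of $D$ over $N^+$.

\subsection{The ambient group}

For a sheet $S$, put $K_S=\varphi(K_{\widehat S})$. Its non-trivial elements move all vertices of $S$ by at least $998L$. The groups $K_S$ with $S\subset\tX^+$ generate $K\cap\Stab(\tX^+)$. By Proposition~\ref{prop:sheets}(2), the sheets form a system of cones in $\tX^+$ with $r=L$. Lemma~\ref{lem:stab} gives
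\begin{equation}\label{eq:KS}
K\cap\Stab(S)=K_S.
\end{equation}
By Lemma~\ref{lem:count}, non-trivial elements of $K\cap\Stab(\tX^+)$ move all vertices of $\tX^+$ by at least $986L$.

Let $\Gamma_1,\dots,\Gamma_d\le\Gamma$ be the fundamental groups of the components of $\widehat X$, and put $H_i=\Gamma_i/(K\cap\Gamma_i)\le H$. By \eqref{eq:KS}, $\varphi$ induces injective homomorphisms $\varphi_i\colon H_i\to H$. Define the multiple HNN extension
\[
G=\bigl\langle H,s_1,\dots,s_d\bigm| s_i^{-1}gs_i=\varphi_i(g)\text{ for }g\in H_i\bigr\rangle.
\]
It contains $H$.

\subsection{Fillings relative to the sheets}

Form $\overline Y$ from $Y$ by attaching discs along all circle fibres, petals and inner cycles lying over vertices of the graph underlying $M$. The group $H$ acts properly and cocompactly on $\overline Y$. Implied constants below do not depend on the domain.

\begin{proposition}\label{prop:relative}\leavevmode
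\begin{enumerate}
\item Let $\gamma$ be a loop of length $n$ in $D/K_D$, where $D$ is a domain. Then $\gamma$ bounds a planar diagram over $D/K_D$ made of $O(n)$ faces and discs, together with holes. The holes are loops in sheets, of lengths $n_j\ge100L$, and
\[
\sum_j(n_j-12L)\le n.
\]
\item Suppose that a loop in $Y$ consists of $k$ arcs in pairwise distinct sheets $S/K_S$ and of $b$ other edges. Then the distances between the ends of the arcs, measured in their sheets, add up to at most $b+12Lk$.
\end{enumerate}
\end{proposition}

\begin{proof}
The rims cut $Y$ into a tree of pieces, each lying over $N^+$ or over $M$. For each piece over $N^+$, replace every excursion of the loop by a shortest arc in the rim through which it leaves. This arc is no longer than the part of the excursion in the adjacent long tube. So the total length, and the number of edges outside the $k$ arcs, do not increase.

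In (1), what remains are loops of total length $O(n)$ in pieces over $M$. These pieces are trees of finite graphs, all filled by discs, so they have linear Dehn function. We may thus work in one component $W$ of $D$ over $N^+$. As cones we take the sets $S\cap W$, with groups $K_S\cap K_W$.

For (2), take a reduced diagram with the $k$ arcs marked, in which all holes have non-trivial holonomy. Then apply Lemma~\ref{lem:count}.

For (1), choose a diagram that minimises
\[
(100L)^2\cdot\#\{\text{holes}\}+\#\{\text{squares}\},
\]
and then the total length of its holes. It is reduced. A hole shorter than $100L$ would have trivial holonomy and could be replaced by fewer than $(100L)^2$ squares. So $n_j\ge100L$, and Lemma~\ref{lem:count} gives the stated inequality. In particular, the holes have total length $O(n)$.

It remains to count squares in the dual van Kampen diagram. Call a vertex \emph{irregular} if it lies on the boundary, lies on a hole, or meets more than four squares. By minimality, all other vertices meet exactly four. Euler's formula shows that there are $O(n)$ corners of squares at irregular vertices.

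Suppose that some square is at gallery distance more than $300L$ from all these corners. Then it is the centre of a grid of side $101L$. This grid is embedded, since $K_W$ moves vertices by at least $986L$. It lies in a sheet by Proposition~\ref{prop:sheets}(3). Replacing it by a hole contradicts minimality. So every square is within bounded gallery distance of such a corner, and there are $O(n)$ squares.
\end{proof}

Let $S$ be a sheet meeting a domain $D$. Let $D'\subset\widehat S$ be the union of the leaves and rows that $\varphi$ maps into $D$. A subdivided row contains at most one row labelled by a filter, and contains one only if it is itself labelled by a filter. Hence $D'$ is a domain. Moreover, $\varphi^{-1}(D)$ consists of $D'$ and parts of adjacent rows, and these collapse onto $D'$.

By collapsing and rounding, each hole in Proposition~\ref{prop:relative}(1) is homotopic in $D/K_D$, across $O(n_j)$ faces, to $\varphi(\gamma_j)$. Here $\gamma_j$ is a loop in some $D'/K_{D'}$, of length at most $x_j=n_j/L$. These numbers satisfy
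\begin{equation}\label{eq:contract}
x_j\ge100,\qquad\sum_j(x_j-12)\le n/L.
\end{equation}

\section{Hyperbolicity and the Dehn function}\label{sec:proof}

\subsection{The group $G$ is hyperbolic}

Let $\mathcal Y$ be the tree of spaces for the splitting of $G$. Its vertex spaces are copies of $\overline Y$. Its edge spaces are products of $[0,1]$ with the $1$-skeleta of the complexes $\widehat S/K_{\widehat S}$. Each is attached by the inclusion at one end and by $\varphi$ at the other. The edge spaces attached by $\varphi$ to a given vertex space correspond to its sheets. The group $G$ acts properly and cocompactly on $\mathcal Y$.

\begin{proposition}\label{prop:hyperbolic}
Every loop of length $n$ in $\mathcal Y$ has area $O(n)$. Hence $G$ is hyperbolic.
\end{proposition}

\begin{proof}
First let the loop lie in a vertex space. Apply Proposition~\ref{prop:relative}(1) with $D=\tX$, and push each $\gamma_j$ across its edge space. This costs $O(n)$ cells. By \eqref{eq:contract}, it leaves loops in vertex spaces of total length at most $2n/L$. Iterating gives area $O(n)$.

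Now view an arbitrary loop as the boundary of a disc. A \emph{pairing} is a family of disjoint chords matching all crossings of edge spaces, where each chord joins two crossings of one edge space in opposite directions. Pairings exist because the loop projects to a tree. The length of a chord is the distance between its two crossings in the edge space. Choose a pairing whose total length $\mu$ is minimal, and represent the chords by geodesics.

Each complementary region gives a loop in a vertex space. Its sides are pieces of the original loop, chords mapped by inclusions, and chords mapped by $\varphi$. Every chord occurs once in each of the last two ways. Whenever two $\varphi$-sides of a region lie in one sheet, replace them by two other chords with the same four ends, so as to split the region in two. Continue until the $\varphi$-sides of each region lie in distinct sheets.

The other sides have not changed, and they have total length at most $n+\mu$. By Proposition~\ref{prop:relative}(2) and rounding, the new $\varphi$-sides are chords of total length at most $(n+\mu+12Ln)/L$. They again form a pairing, so
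\[
L\mu\le n+\mu+12Ln.
\]
Thus $\mu=O(n)$. The original pairing therefore cuts the loop into corridors of total area $O(n)$ and loops in vertex spaces of total length $O(n)$. The first paragraph completes the proof.
\end{proof}

\subsection{The upper bound}

\begin{lemma}\label{lem:cost}
Each circle fibre, petal and inner cycle of $Z_k$ lifts to a loop of area $O(f(4L^k))$ in $\overline Y$. In particular, $\overline Y$ is simply connected and $H$ is finitely presented.
\end{lemma}

\begin{proof}
A tube in $Z_k$ has area $O(L^{2k})$, and $L^{2k}=O(f(4L^k))$. Every loop in question is joined by a tube to a hub, or to the outer cycle of a flower. So it suffices to treat the hubs $(q,w)$ with $|w|=k$. For $k=0$ they bound discs.

The stub, the long tube and the flower reduce $(\hR,\xi w)$ to $L+2$ copies of $(\hR,w)$. Since $L+2<L^2$, induction shows that $(\hR,w)$ has area $O(L^{2k})$. In the same way, the hubs $(\hQ,\xi w)$ and $(\hP,w)$ reduce to one another at cost $O(L^{2k})$.

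If $\theta_1$ or $\theta_2$ is defined on $w$, then a tube joins $(\hP,w)$ to $(\hR,w)$, and the area is $O(L^{2k})$. Otherwise $w=w_{r,j}u$ with $j<t(r)$. We then pass to $(\hQ,w_{r,j+1}u)$, and along the $\theta_3$-tube to $(\hP,w_{r,j+1}u)$. We repeat until $j=t(r)$. The costs form a geometric series with sum $O(L^{2(t(r)+1+|u|)})$. Since $f(n)/n^2$ is non-decreasing and $r+1+|u|\le k$, this is $O(f(4L^k))$.

Finally, $\pi_1Y=K$ is normally generated by these loops.
\end{proof}

\begin{proposition}\label{prop:upper}
We have $\delta_H\preccurlyeq f$.
\end{proposition}

\begin{proof}
Start with a loop of length $n$ in $Y$. Apply Proposition~\ref{prop:relative}(1) to it, then to the resulting loops $\gamma_j$ in their domains, and so on. A loop of the $k$-th generation lies in a domain that maps to $\tX$ by a composite of $k$ copies of $\varphi$. This composite sends each face to $L^{2k}$ faces, and the boundary of each disc to a loop as in Lemma~\ref{lem:cost}. So each cell used in the $k$-th generation costs $O(f(4L^k))$ in $\overline Y$.

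If a loop of length at most $x$ has any descendants, then \eqref{eq:contract} gives
\[
\sum_j(x_j-13)\le x/L-1\le(x-13)/L.
\]
All $x_j$ are at least $100$. Hence the $k$-th generation has total length at most $2n/L^k$, and it is empty once $L^k>n$. Since $f(4L^k)\le(L^k/n)^2f(4n)$ for $L^k\le n$, the total area is at most a constant times
\[
\sum_{L^k\le n}\frac n{L^k}\,f(4L^k)\le f(4n)\sum_{L^k\le n}\frac{L^k}n\le2f(4n).\qedhere
\]
\end{proof}

\subsection{The lower bound}

\begin{proposition}\label{prop:lower}
We have $f\preccurlyeq\delta_H$.
\end{proposition}

\begin{proof}
Let $\gamma$ be a lift to $Y$ of the hub $(\hP,w_{r,r})$. It has length $\ell L^{r+1}$. Let $c$ be a $2$-chain in $\overline Y$ with boundary $\gamma$.

Since $\gamma$ is horizontal, the part of $c$ in any row is the product of $[0,1]$ with a $1$-cycle in the middle leaf. By Lemma~\ref{lem:tree}(2), this cycle is uniquely a combination of the circles coming from cones in that leaf. For each row $R$ of $Z$, let $z(R)$ be the sum of the coefficients of all its lifts, and let $|R|$ be its circumference. The same lemma gives
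\begin{equation}\label{eq:mass}
\|c\|_1\ge\tfrac12\sum_R|z(R)|\,|R|.
\end{equation}

The direct sum decompositions are compatible with the maps from rows to leaves. Hence $\sum z(R)R$ is a $2$-chain in $Z$ whose boundary is $(\hP,w_{r,r})$, up to cycles in fibres of $Z_0$. Away from $Z_0$ this has three consequences:
\begin{itemize}
\item $z$ is constant along tubes and across glued rims;
\item $z$ vanishes on tubes with a gap;
\item at each flower, $z$ has the same absolute value on the tubes at the inner and outer cycles.
\end{itemize}

Consider the hub $(\hP,w_{r,j})$ with $j<t(r)$. By Proposition~\ref{prop:machine}, both tubes from it towards $\hR$ have gaps. For $j=r$, so does its $\theta_3$-tube. The remaining tubes lead through flowers and stubs to the hubs $(\hQ,\xi w_{r,j})$. The only other tube at such a hub is its $\theta_3$-tube, and this has a gap unless $\xi w_{r,j}=w_{r,j+1}$. By induction on $j$, we get $|z|=1$ on the $\theta_3$-tube ending at $(\hP,w_{r,j+1})$.

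At $(\hP,w_{r,t(r)})$, the $\theta_1$-tube has a gap and all flowers lead to gaps. So $|z|=1$ along its $\theta_2$-tube. This tube has more than $L^{t(r)}$ rows, each of circumference more than $2L^{t(r)}$. By \eqref{eq:mass}, the area of $\gamma$ is at least $L^{2t(r)}$. Proposition~\ref{prop:machine}(1) now gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The group $H$ is a subgroup of $G$, which is hyperbolic by Proposition~\ref{prop:hyperbolic}. It is finitely presented by Lemma~\ref{lem:cost}, and $\delta_H\asymp f$ by Propositions~\ref{prop:upper} and~\ref{prop:lower}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
In (1), computing $\alpha m$ up to a bounded error requires only $\log_2m+O(1)$ digits of $\alpha$, so $n^\alpha$ is admissible. The functions in (2) are admissible after modifying them for small $n$. For (3), let $F$ be recursive and non-decreasing. Choose a non-decreasing time-constructible function $T$ with $T(m)\ge\log_2F(2^{m+1})$. The function given for $n\ge1$ by $n^22^{T(\lfloor\log_2n\rfloor)}$ extends to an admissible function, and it is at least $F$.
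\end{proof}

\begin{thebibliography}{99}

\bibitem{Alo} J. M. Alonso, \emph{In\'egalit\'es isop\'erim\'etriques et quasi-isom\'etries}, C. R. Acad. Sci. Paris S\'er. I Math. 311 (1990).

\bibitem{BM} L. Bartholdi and I. Mitrofanov, \emph{The word and order problems for self-similar and automata groups}, Groups Geom. Dyn. 14 (2020).

\bibitem{BeF} M. Bestvina and M. Feighn, \emph{A combination theorem for negatively curved groups}, J. Differential Geom. 35 (1992).

\bibitem{Bra} N. Brady, \emph{Branched coverings of cubical complexes and subgroups of hyperbolic groups}, J. London Math. Soc. 60 (1999).

\bibitem{BB} N. Brady and M. R. Bridson, \emph{There is only one gap in the isoperimetric spectrum}, Geom. Funct. Anal. 10 (2000).

\bibitem{BF} N. Brady and M. Forester, \emph{Snowflake geometry in CAT(0) groups}, arXiv:1602.08379.

\bibitem{BT} N. Brady and H. C. Tran, \emph{Superexponential Dehn functions inside CAT(0) groups}, arXiv:2102.13572.

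\bibitem{BH} M. R. Bridson and A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem{DR1} P. Dani and T. Riley, \emph{Fractional distortion in hyperbolic groups}, arXiv:2403.08645.

\bibitem{DR2} P. Dani and T. Riley, \emph{The distortion of finitely generated subgroups in hyperbolic groups}, arXiv:2611.26326.

\bibitem{DRS} B. Durand, A. Romashchenko and A. Shen, \emph{Fixed-point tile sets and their applications}, J. Comput. System Sci. 78 (2012).

\bibitem{GS} S. Gersten and H. Short, \emph{Some isoperimetric inequalities for kernels of free extensions}, Geom. Dedicata 92 (2002).

\bibitem{Gro} M. Gromov, \emph{Hyperbolic groups}, in: Essays in group theory, Springer, 1987.

\bibitem{HS} J. Hartmanis and R. E. Stearns, \emph{On the computational complexity of algorithms}, Trans. Amer. Math. Soc. 117 (1965).

\bibitem{HK} G. C. Hruska and B. Kleiner, \emph{Hadamard spaces with isolated flats}, Geom. Topol. 9 (2005).

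\bibitem{KP} J. Kari and P. Papasoglu, \emph{Deterministic aperiodic tile sets}, Geom. Funct. Anal. 9 (1999).

\bibitem{KLS} R. Kropholler, C. Llosa Isenrich and I. Soroko, \emph{Explicit polynomial bounds on Dehn functions of subgroups of hyperbolic groups}, arXiv:2501.01688.

\bibitem{Llo} C. Llosa Isenrich, \emph{From the second BNSR invariant to Dehn functions of coabelian subgroups}, arXiv:2404.12334.

\bibitem{LS} R. C. Lyndon and P. E. Schupp, \emph{Combinatorial group theory}, Springer, 1977.

\bibitem{Mar} B. Martelli, \emph{A 4-dimensional pseudo-Anosov homeomorphism}, arXiv:2511.10530.

\bibitem{Moz} S. Mozes, \emph{Tilings, substitution systems and dynamical systems generated by them}, J. Analyse Math. 53 (1989).

\bibitem{Ols} A. Yu. Olshanskii, \emph{Polynomially-bounded Dehn functions of groups}, J. Comb. Algebra 2 (2018).

\bibitem{Rob} R. M. Robinson, \emph{Undecidability and nonperiodicity for tilings of the plane}, Invent. Math. 12 (1971).

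\bibitem{SBR} M. V. Sapir, J.-C. Birget and E. Rips, \emph{Isoperimetric and isodiametric functions of groups}, Ann. of Math. 156 (2002).

\bibitem{Wis} D. T. Wise, \emph{The structure of groups with a quasiconvex hierarchy}, Ann. of Math. Stud. 209, Princeton University Press, 2021.

\end{thebibliography}

\end{document}
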